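\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newtheorem{exam}[teo]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\De}{\mathbb{D}^{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}

\title[Admissible data for the planar Calder\'on problem]{A Characterization of the Admissible Data in the Planar Calder\'on Problem}
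\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multiscale method of Modin, Nachman and Rondi for the Calder\'on problem raises two questions about the measured data. Can conductivities fit them arbitrarily well, and does a regular conductivity fit them exactly? We answer both in the plane, for operators that differ from the homogeneous Dirichlet-to-Neumann map by a smooth kernel. Such an operator is a limit of Dirichlet-to-Neumann maps if and only if its kernel is totally positive. It is the Dirichlet-to-Neumann map of a smooth conductivity if and only if, in addition, an explicit Fredholm determinant satisfies a condition of Szeg\H{o} type. The geometric means of this determinant decay at most polynomially exactly when the isotropic form $\gamma$ of the conductivity has $\log\gamma\in H^1$, and the exponent is a multiple of the Dirichlet energy of $\log\gamma$. Examples show that neither condition can be dropped.
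\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{introsec}

Modin, Nachman and Rondi \cite{MNR} carried the hierarchical decomposition of Tadmor, Nezzar and Vese \cite{TNV} over to nonlinear inverse problems, with the Calder\'on problem as their main example. Given a measured Neumann-to-Dirichlet map $\hat{\cN}$, their algorithm drives the misfit down to
\[
\delta_0=\inf_\sigma\|\hat{\cN}-\cN(\sigma)\|.
\]
A tighter version converges along subsequences when this infimum is attained by a conductivity of bounded variation. One would like to tell from $\hat{\cN}$ itself whether $\delta_0$ vanishes, and whether a regular conductivity produces the data.

This is the characterization problem. In the plane, uniqueness and reconstruction are well understood \cite{Nac,BU,AP,APL,NRT,Har}. Much less is known about which operators occur as data.

For resistor networks the answer is known. We call $(p_1,\dots,p_n;q_1,\dots,q_n)$ a \emph{circular pair} if $p_1,\dots,p_n,q_n,\dots,q_1$ are distinct and in cyclic order. The following result is from \cite{CIM}; see also \cite{CGV}.

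\begin{teo}[\textbf{Curtis--Ingerman--Morrow}]\label{CIMthm}
Let $M$ be a real symmetric $m\times m$ matrix with zero row sums. Then $M$ is the Dirichlet-to-Neumann matrix of a resistor network embedded in the closed disc, with its boundary nodes in cyclic order on the circle, if and only if $\det(-M_{p_iq_j})\geq0$ for every circular pair.
\end{teo}

Ingerman and Morrow \cite{IM}, looking for a continuum version, proved that the kernel of a Dirichlet-to-Neumann map obeys the same inequalities. Their work leaves open what must be added to obtain a sufficient condition.

Our first aim is to determine what these inequalities mean on their own. By Theorem~\ref{closurethm} they describe the closure of the set of data. By Example~\ref{holeex} they do not describe the set itself.

Our main aim is to find the missing condition. To a boundary operator we attach an explicit Fredholm determinant $\tau(k)$, $k\in\C$. Theorems~\ref{smooththm} and \ref{energythm} show that the inequalities of Ingerman and Morrow, together with a condition on the size of $\tau$ at infinity, characterize the data of smooth conductivities and of conductivities of finite energy. Behind this lies the sum rule
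\begin{equation}\label{sumrule}
\lim_{\rho\to\infty}\frac{-1}{2\pi\log\rho}\int_0^{2\pi}\log\tau(\rho e^{i\theta})\,d\theta
=\frac1{8\pi}\int_\C|\nabla\log\gamma|^2,
\end{equation}
where $\gamma$ is the conductivity in isothermal coordinates. The point is that finiteness of the left-hand side \emph{produces} $\gamma$. The model for such a statement is Szeg\H{o}'s theorem and its extension by Killip and Simon \cite{KS}, from whom we borrow the idea of proving a sum rule by two semicontinuity arguments.

Characterizations were known for layered media \cite{Ing} and for Riemann surfaces, that is, for tensors of determinant one \cite{HM,BK}. Conditions expressed through Faddeev scattering data go back to Henkin and Novikov \cite{HN,Nov}. In three dimensions, the closure of the diffusion energies was found by Camar-Eddine and Seppecher \cite{CS}. We know of no earlier necessary and sufficient condition of the present kind for general smooth planar conductivities.

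Several of our tools are known. The $\bar\partial$-equation in $k$ is due to Beals and Coifman \cite{BC} and Nachman \cite{Nac}. We use it in the form given by Astala and P\"aiv\"arinta \cite{AP}, along with their bound on its coefficient and their use of logarithms of solutions. Isothermal coordinates were recovered from large $k$ asymptotics in \cite{APL}. The determinant is a real-linear version of the tau function of Segal and Wilson \cite{SW}; see \cite{Per} for a related determinant. The passage from continuum data to a network follows \cite{BDG}. The new step is to show that total positivity gives an arbitrary operator all the a priori bounds that these methods normally draw from an existing conductivity.

We do not describe the exact range for merely bounded conductivities, nor for prescribed ellipticity constants.

The results are stated in Section~\ref{mainsec}. The closure is determined in Section~\ref{closuresec}. Section~\ref{detsec} studies the determinant, Section~\ref{dbarsec} studies the $\bar\partial$-equation, and Section~\ref{proofsec} completes the proofs. Appendix~\ref{optsec} contains the counterexamples.

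\section{Background and main results}\label{mainsec}

We identify $\mathbb{R}^2$ with $\C$. We write $\D$ for the unit disc, $\T$ for its boundary and $\De=\{|z|>1\}$. Integrals over $\C$ are taken with respect to area.

\subsection{Total positivity and approximate data}

A \emph{conductivity tensor} is a measurable symmetric matrix field $\sigma$ whose eigenvalues lie between two positive constants. These constants may depend on $\sigma$. A \emph{$\sigma$-map} is a function $F=u+iv\in W^{1,1}_\loc$ such that $\sigma\nabla u\cdot\nabla u\in L^1_\loc$ and
\begin{equation}\label{sigmamap}
\nabla v=(\sigma\nabla u)^\perp,\qquad (x_1,x_2)^\perp=(-x_2,x_1).
\end{equation}
Thus $u$ is a potential and $v$ is its stream function. Where $\sigma=I$, the map $F$ is holomorphic.

The Dirichlet-to-Neumann map is given by $\Lambda_\sigma u=\partial_\theta v$ on $\T$. Its inverse on the space $L^2_*(\T)$ of functions with zero mean is $\cN(\sigma)$. For $\sigma=I$ we write $\Lambda_0$.

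Let $\cD$ be the set of operators $\Lambda=\Lambda_0+K$ such that $K$ has a real symmetric $C^\infty$ kernel, $\Lambda1=0$, and $\langle\Lambda f,f\rangle>0$ for nonconstant real $f$. We give $\cD$ the $C^\infty$ topology of the kernels. Smoothness of $K$ corresponds to the usual normalization that the body is homogeneous at its boundary. By the Douglas formula,
\begin{equation}\label{jump}
\langle\Lambda f,f\rangle=\frac12\int_\T\int_\T J(x,y)|f(x)-f(y)|^2,\qquad J(x,y)=\frac1{\pi|x-y|^2}-K(x,y).
\end{equation}

\begin{defin}
An operator $\Lambda\in\cD$ is \emph{totally positive} if
\begin{equation}\label{TP}
\det\big(J(x_i,y_j)\big)_{i,j=1}^n\geq0
\end{equation}
for every $n\geq1$ and every circular pair $(x_1,\dots,x_n;y_1,\dots,y_n)$ on $\T$.
\end{defin}

\begin{teo}\label{closurethm}
For $\Lambda\in\cD$ the following are equivalent.
\begin{enumerate}[a)]
\item $\Lambda$ is totally positive.
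\item $\Lambda$ is the limit in $\cD$ of maps $\Lambda_{\sigma_j}$, where each $\sigma_j$ is smooth, scalar and equal to $1$ near $\T$.
\item The infimum of $\|\Lambda^{-1}-\cN(\sigma)\|_{\mathcal{L}(L^2_*(\T))}$ over all conductivity tensors $\sigma$ on $\D$ is zero.
\end{enumerate}
\end{teo}

In the language of \cite{MNR}, the data are totally positive exactly when $\delta_0$ tends to zero as the ellipticity bounds are relaxed.

\subsection{The determinant}

Let $\Lambda\in\cD$. For $g$ in the Hardy space $H^2(\D)$, let $Rg$ be the holomorphic function in $\De$ which vanishes at infinity and satisfies
\begin{equation}\label{Rdef}
\Re Rg=(\Lambda_0+\Lambda)^{-1}(\Lambda_0-\Lambda)\Re g\quad\text{on }\T.
\end{equation}
The operator $R$ is real-linear and smoothing. We also write $R$ for the operator on real functions that appears on the right-hand side.

Let $\cE$ be the real vector space of functions $F$ which are holomorphic in $\De$, smooth up to $\T$, and satisfy $\partial_\theta\Im F=\Lambda\Re F$ on $\T$. Splitting the Laurent series of $F$ shows that
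\[
\cE=\{g+Rg:\ g\text{ entire}\}.
\]

For $k\in\C$ define a complex-linear operator, independent of $\Lambda$, by
\begin{equation}\label{Gamma}
\Gamma_kz^{-n}=\sum_{m\geq0}\frac{(-1)^nk^{m+n}}{(m+n)\,m!\,(n-1)!}\,z^m,\qquad n\geq1.
\end{equation}
We regard $H^2(\D)$ as a real Hilbert space. Then $\Gamma_kR$ is of trace class, and we set
\begin{equation}\label{taudef}
\tau(k)=\det(I+\Gamma_kR),\qquad L(\rho)=-\frac1{2\pi}\int_0^{2\pi}\log|\tau(\rho e^{i\theta})|\,d\theta.
\end{equation}
The function $\tau$ is real-analytic and $\tau(0)=1$. If $\tau(k)\neq0$ and $c\in\C$, we put
\begin{equation}\label{Fdef}
F^c(\cdot,k)=g^c+Rg^c,\qquad g^c=(I+\Gamma_kR)^{-1}(ce^{kz}).
\end{equation}

\subsection{The exact data}

Our main result is the following.

\begin{teo}\label{smooththm}
An operator $\Lambda$ is the Dirichlet-to-Neumann map on $\D$ of a conductivity tensor $\sigma\in C^\infty(\C)$ with $\sigma=I$ on $\De$ if and only if
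\begin{enumerate}[1)]
\item $\Lambda$ belongs to $\cD$ and is totally positive;
\item there are constants $E$ and $C$ such that, for every $N$,
\[
L(\rho)=E\log\rho+C+O(\rho^{-N})\quad\text{as }\rho\to\infty.
\]
\end{enumerate}
One can take $\sigma$ scalar if and only if, in addition, $k^{-1}\log|F^1(z,k)|\to\Re z$ for $|z|=2$ as $k\to+\infty$ along the real axis.
\end{teo}

The leading term of $L$ alone corresponds to the regularity class of \cite{NRT}. To state this we use isothermal coordinates. Let $\Sigma$ be the class of univalent functions $\Phi(z)=z+O(1/z)$ in $\De$.

\begin{defin}
A \emph{body of finite energy} is a pair $(\gamma,\Phi)$, where $\Phi\in\Sigma$ and $\gamma$ is a positive function with $\log\gamma\in H^1(\C)$ and $\gamma=1$ a.e.\ on $\Phi(\De)$. It \emph{has data} $\Lambda\in\cD$ if $G\circ\Phi\in\cE$ for every $\gamma$-map $G$ on $\C$.
\end{defin}

Here $\gamma$-maps are defined by \eqref{sigmamap}, although $\gamma$ and $1/\gamma$ may be unbounded. The definition says that voltages and currents, read on $\T$ through $\Phi$, are related by $\Lambda$. Every tensor $\sigma$ as in Theorem~\ref{smooththm} gives a body with data $\Lambda_\sigma$. If $\sigma$ is scalar, this body is $(\sigma,\mathrm{id})$.

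\begin{teo}\label{energythm}
An operator $\Lambda\in\cD$ is the data of a body of finite energy if and only if it is totally positive and
\begin{equation}\label{szego}
\liminf_{\rho\to\infty}\frac{L(\rho)}{\log\rho}<+\infty.
\end{equation}
In that case the body is unique and the sum rule \eqref{sumrule} holds.
\end{teo}

The proof builds $\gamma$ one dyadic scale at a time; see Remark~\ref{multirem}.

\section{The closure of the data: proof of Theorem~\ref{closurethm}}\label{closuresec}

\subsection{Necessity and dilations}\label{necsub}

Ingerman and Morrow \cite{IM} proved \eqref{TP} for the kernel of $\Lambda_\sigma$ when $\sigma\in C^2(\overline\D)$ is scalar. A smooth tensor on $\overline\D$ becomes scalar after an orientation preserving diffeomorphism of $\overline\D$. This multiplies the rows and columns in \eqref{TP} by positive factors, so \eqref{TP} holds for smooth tensors as well.

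Condition \eqref{TP} is equivalent to
\begin{equation}\label{TPweak}
\det\big(-\langle\Lambda f_i,h_j\rangle\big)\geq0
\end{equation}
for all smooth $f_i,h_j\geq0$ supported in disjoint closed arcs that form a circular pair. If $\sigma_j\to\sigma$ a.e.\ with uniform ellipticity bounds, then $\Lambda_{\sigma_j}\to\Lambda_\sigma$ weakly. Hence \eqref{TPweak} holds for every conductivity tensor.

Now let $\sigma$ be a tensor on $\C$ which equals $I$ outside some disc. For a polynomial $p$, let $R_\sigma p=O(1/z)$ be the function for which $p+R_\sigma p$ extends from a neighbourhood of infinity to a $\sigma$-map on $\C$. The \emph{entry} $R_{nm}$ is the real-linear map taking $c$ to the coefficient of $z^{-n}$ in $R_\sigma(cz^m)$.

If $\sigma=I$ on $\De$, then $R_\sigma$ is given by \eqref{Rdef}. It is a self-adjoint contraction for the form $Q_0(f,h)=\langle\Lambda_0f,h\rangle$. Replacing $\sigma$ by $\sigma(\cdot/r)$ multiplies $R_{nm}$ by $r^{n+m}$. Therefore
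\begin{equation}\label{entries}
|R_{nm}|\leq\sqrt m\,\rho^{n+m}\quad\text{if }\sigma=I\text{ for }|z|>\rho.
\end{equation}

\begin{lem}\label{dilationlem}
Let $\Lambda\in\cD$. Let $\sigma_j$ be tensors equal to $I$ for $|z|>\rho_j$, where $\rho_j\to1$. Suppose that the entries of $R_{\sigma_j}$ converge to those of $R$. Then, along a subsequence, there are $r_j\to1$ with $r_j\rho_j<1$ such that $\Lambda_{\sigma_j(\cdot/r_j)}\to\Lambda$ in $\cD$.
\end{lem}

\begin{proof}
Fix $r<1$. By \eqref{entries}, the operators $R_{\sigma_j(\cdot/r)}$ converge as smooth kernels to the operator with entries $r^{n+m}R_{nm}$. As $r\to1$ the latter converges to $R$ in the same sense. On functions with zero mean, $I+R=2(\Lambda_0+\Lambda)^{-1}\Lambda_0$ is invertible and $K=-2\Lambda_0R(I+R)^{-1}$. So $K$ depends continuously on $R$, and a diagonal argument concludes the proof.
\end{proof}

\subsection{From networks to conductivities}

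\begin{proof}[Proof of Theorem~\textnormal{\ref{closurethm}}]
We first show that a) implies b). For a quadratic form $Q:H^{1/2}(\T)\to[0,+\infty]$ which is invariant under adding constants, and a real trigonometric polynomial $h$, put
\[
V(Q,h)=\inf_f\{Q(f)+Q_0(f,f)-4Q_0(f,h)\}.
\]
From now on $Q$ is the form of $\Lambda$, and $Q_\sigma$ is that of $\Lambda_\sigma$. The minimizer for $Q$ solves $(\Lambda+\Lambda_0)f=2\Lambda_0h$. Thus $V(Q,h)=-2Q_0(h+Rh,h)$, and likewise for $Q_\sigma$. By polarization and Lemma~\ref{dilationlem}, it suffices to find smooth scalar $\sigma_j$, equal to $1$ near $\T$, with $V(Q_{\sigma_j},h)\to V(Q,h)$ for each $h$ in a countable family. We do this in two steps.

\emph{Step 1: a network.} Take $m$ equal closed arcs $I_1,\dots,I_m$ separated by gaps of length $m^{-2}$. For $i\neq j$ put $M_{ij}=-\int_{I_i}\int_{I_j}J$, and choose the diagonal so that the row sums vanish. Each circular minor of $-M$ is an integral of determinants \eqref{TP}. By Theorem~\ref{CIMthm}, $M$ is the matrix of a planar network.

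Set $Q_m(f)=Ma\cdot a$ if $f$ equals a constant $a_i$ on each $I_i$, and $Q_m(f)=+\infty$ otherwise. When finite, $Q_m(f)$ is the integral \eqref{jump} restricted to $(\bigcup I_i)^2$. We claim that $V(Q_m,h)\to V(Q,h)$.

The minimizers for $Q_m$, taken with zero mean, are bounded in $H^{1/2}$. A subsequence converges weakly and a.e. Since $J\geq0$ and the total length of the gaps tends to zero, Fatou's lemma gives $\liminf V(Q_m,h)\geq V(Q,h)$.

Conversely, the minimizer $f$ for $Q$ is smooth. Let $f_m$ be equal on $I_i$ to the value of $f$ at the midpoint, and affine on the gaps. Then $\|f_m-f\|_{L^2}=O(m^{-1})$ and $\|f_m-f\|_{H^1}=O(m^{1/2})$, so $f_m\to f$ in $H^{1/2}$. As $Q_m(f_m)\leq Q(f_m)$, the claim follows.

\emph{Step 2: a conductivity.} Fix $m$, and discard the components of the network that contain no boundary node. Thicken the nodes to disjoint closed Jordan regions. The region of the $i$-th boundary node meets $\T$ in $I_i$, and the others lie in $\D$. Thicken the edges to disjoint curvilinear quadrilaterals, each attached to its two nodes along opposite sides. We choose the shapes so that their union with $\overline{\De}$ is the closure of a Lipschitz domain $O$.

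On each quadrilateral choose a constant conductivity such that the least energy of a function equal to $0$ and $1$ on the two ends is the conductance of the edge. Define $\sigma_\lambda$ by these constants on the edges, by $\lambda$ on the nodes, and by $1/\lambda$ on the rest of $\D$. We claim that $V(Q_{\sigma_\lambda},h)\to V(Q_m,h)$ as $\lambda\to\infty$.

The minimizing potentials, with zero mean on $\T$ and extended harmonically to $\De$, are bounded in $H^1$ on bounded parts of $O$. A weak limit is constant on every node. Its energy on the quadrilaterals is at least the network energy of these constants. This gives the lower bound.

For the upper bound, take the minimizer for $Q_m$. Extend it harmonically to $\De$, and optimally to the nodes and the edges. Since $O$ is Lipschitz, the result extends to a function in $H^1_\loc(\C)$. Its energy on $\D\setminus O$ is $O(1/\lambda)$, which proves the claim.

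Finally, approximate $\sigma_\lambda$ a.e., with uniform bounds, by smooth conductivities equal to $1$ near $\T$. A diagonal argument gives b).

Clearly b) implies c), and b) implies a) by Subsection~\ref{necsub}. It remains to deduce b) from c). The map $\Lambda\mapsto\Lambda^*=-\partial_\theta\Lambda^{-1}\partial_\theta$ is a continuous involution of $\cD$. Exchanging potential and stream function shows that
\[
-\partial_\theta\,\cN(\sigma)\,\partial_\theta=\Lambda_{\sigma/\det\sigma}.
\]
If c) holds, then $\Lambda^*$ is a weak limit of Dirichlet-to-Neumann maps, so it satisfies \eqref{TPweak}. By the first part, $\Lambda^*=\lim\Lambda_{\sigma_j}$ with $\sigma_j$ as in b). Hence $\Lambda=\lim\Lambda_{1/\sigma_j}$.
\end{proof}

\section{The determinant and the exponential solutions}\label{detsec}

For a Laurent series, $P_+$ denotes the projection on the nonnegative powers and $\Res$ the coefficient of $z^{-1}$. Since $P_+(zw)=zP_+w+\Res w$, we have
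\begin{equation}\label{dGamma}
\partial_k\big(e^{kz}P_+(e^{-kz}h)\big)=-e^{kz}\Res(e^{-kz}h).
\end{equation}
Integrating from $k=0$ with $h=z^{-n}$ gives \eqref{Gamma}. Hence $\Gamma_kh=e^{kz}P_+(e^{-kz}h)$. By \eqref{dGamma} this is an entire function of $z$, which depends smoothly on $k$.

\begin{lem}\label{alglem}
Let $\Lambda\in\cD$.
\begin{enumerate}[i)]
\item If $\tau(k)=0$, there is a nonzero $F\in\cE$ with $e^{-kz}F\to0$ at infinity. If $\tau(k)\neq0$, then $F^c$ is the only element of $\cE$ with $e^{-kz}F\to c$, and
\begin{equation}\label{expansion}
F^c(z,k)=e^{kz}\Big(c+\frac{\alpha(k)c+s(k)\bar c}{z}+O(z^{-2})\Big)
\end{equation}
with smooth coefficients $\alpha$ and $s$.
\item $\partial_k\log|\tau|=-\alpha$ wherever $\tau\neq0$.
\item For every polynomial $p$, the function $p+Rp$ is a limit of real linear combinations of the $F^c(\cdot,k)$, in $C^\infty$ on compact subsets of $\overline{\De}$. In particular, the functions $\Re F^c(\cdot,k)$ span a dense subspace of $C^\infty(\T)$.
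\end{enumerate}
\end{lem}

\begin{proof}
For $F=g+Rg$, the condition $e^{-kz}F\to c$ means $P_+(e^{-kz}F)=c$. This is the equation $(I+\Gamma_kR)g=ce^{kz}$, all of whose solutions are entire. The solution depends real-linearly on $c$, which gives i).

Differentiate $\log|\tau|$ in the real direction $\kappa\in\C$. By \eqref{dGamma}, the derivative of $\Gamma_kR$ is $g\mapsto-\kappa e^{kz}\Res(e^{-kz}Rg)$, which factors through $\C$. By cyclicity of the trace, the derivative of $\log|\tau|$ is the real trace of
\[
c\mapsto-\kappa\Res(e^{-kz}Rg^c)=-\kappa(\alpha c+s\bar c).
\]
This trace is $-2\Re(\kappa\alpha)$, which gives ii).

We have $g^c=ce^{kz}-\Gamma_kRg^c$. By \eqref{Gamma}, the coefficient of $z^l$ in the last term is $O(k^{l+1})$. So the $m$-th derivative of $g^c$ at $k=0$ along the real axis is $cz^m$ plus a polynomial of lower degree. Induction on $m$ gives the first part of iii). The second follows since $I+R$ is invertible on $C^\infty(\T)$.
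\end{proof}

We recall that $\Sigma$ is compact under locally uniform convergence. Every $\varphi=z+\varphi_1/z+\cdots$ in $\Sigma$ satisfies $|\varphi_1|\leq1$ and $|\varphi(z)|\leq2|z|$, and omits only values of modulus at most $2$. For these facts, and for the Stoilow factorization used below, see \cite{AIM}.

The next proposition is where total positivity enters.

\begin{prop}\label{posprop}
Let $\Lambda\in\cD$ be totally positive. Then $\tau>0$ on $\C$. For $c,k\neq0$ we have $F^c(\cdot,k)=ce^{k\varphi}$, for some $\varphi\in\Sigma$ depending on $c$ and $k$.
\end{prop}

\begin{proof}
Suppose first that $\Lambda=\Lambda_\sigma$, with $\sigma$ smooth and equal to $I$ near $\T$ and on $\De$. Let $F\in\cE$ satisfy $e^{-kz}F\to c$. Then $F$ extends to a $\sigma$-map on $\C$, which is quasiregular.

By the Stoilow factorization, $F=H\circ\varphi$, where $H$ is entire and $\varphi$ is a quasiconformal homeomorphism of $\C$ whose restriction to $\De$ lies in $\Sigma$. Since $e^{-k\zeta}H(\zeta)\to c$, Liouville's theorem gives $F=ce^{k\varphi}$. The case $c=0$ shows that $\tau(k)\neq0$.

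For $c\neq0$ we get $\alpha c+s\bar c=ck\varphi_1$, so $|\alpha|\leq|k|$. Lemma~\ref{alglem} ii) then gives $\tau(k)\geq e^{-|k|^2}$.

This bound does not depend on $\sigma$. By Theorem~\ref{closurethm} it passes to every totally positive $\Lambda$. The functions \eqref{Fdef} of the approximating conductivities therefore converge to those of $\Lambda$. We conclude by the compactness of $\Sigma$.
\end{proof}

Write $F^c=cA+\bar cB$, where $A$ and $B$ are holomorphic in $z$. Put $\psi_\pm=A\pm\bar B$ and $t=\bar s$. Then
\begin{equation}\label{Fpsi}
F^c=\Re(c\psi_+)+i\Im(c\psi_-),\qquad\psi_\pm(z,0)=1.
\end{equation}

\begin{lem}\label{idlem}
Let $\Lambda\in\cD$ be totally positive. Then $A\neq0$ and $|B/A|\leq1/|z|$ in $\De$, and $|s|\leq1$. Moreover,
\begin{gather}
\partial_{\bar k}\psi_\pm=\pm t\,\overline{\psi_\pm},\label{dbar}\\
\bar k\,t(-k)=-k\,\overline{t(k)},\label{sym}\\
L(\rho)=\frac2\pi\int_{|k|<\rho}|s(k)|^2\log\frac\rho{|k|}.\label{jensen}
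\end{gather}
\end{lem}

\begin{proof}
Since $F^c$ has no zeros for $c\neq0$, we have $|A|\neq|B|$. At infinity $B/A=s/z+O(z^{-2})$. Thus $|B|<|A|$ throughout $\De$, and the Schwarz lemma gives the two bounds.

Write $k=k_1+ik_2$. The function $\partial_{k_1}F^c-\partial_{k_2}F^{-ic}$ belongs to $\cE$. By \eqref{expansion} it equals $e^{kz}(2s\bar c+O(1/z))$. Hence
\begin{equation}\label{realdbar}
\partial_{k_1}F^c-\partial_{k_2}F^{-ic}=F^{2s\bar c}.
\end{equation}
This says that $\partial_{\bar k}A=\bar sB$ and $\partial_kB=sA$, and \eqref{dbar} follows.

The terms of order $1/z$ in $\partial_{\bar k}A=\bar sB$ give $\partial_{\bar k}\alpha=|s|^2$. Therefore $\Delta_k\log\tau=-4|s|^2$, and Jensen's formula gives \eqref{jensen}.

The symmetry of $\Lambda$ means that
\begin{equation}\label{recip}
\Im\oint F\,d\tilde F=0\quad\text{for }F,\tilde F\in\cE,
\end{equation}
where the integral is taken over $\T$ or any larger circle. Take $F=F^c(\cdot,k)$ and $\tilde F=F^{d}(\cdot,-k)$. The residue at infinity gives
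\[
\Re\big[k\big((\alpha(k)+\alpha(-k))cd+s(-k)c\bar d+s(k)\bar cd\big)\big]=0
\]
for all $c,d\in\C$. So $ks(-k)=-\overline{ks(k)}$, which is \eqref{sym}.
\end{proof}

\begin{oss}\label{scalerem}
Let $\sigma$ be a smooth tensor on $\C$ equal to $I$ outside some disc. For small $r$, the map $\Lambda_{\sigma(\cdot/r)}$ lies in $\cD$ and is totally positive. Hence there is a unique $\sigma$-map on $\C$ of the form \eqref{expansion}, and $\sigma$ has a coefficient $s$. For $c,k\neq0$ this map is $ce^{k\varphi}$, with $\varphi$ a homeomorphism of $\C$.

Since \eqref{realdbar} is a real-linear relation between $\sigma$-maps, it holds for all $z\in\C$, and so does \eqref{dbar}. The coefficient of $\sigma(\cdot/r)$ is $rs(rk)$. Pulling $\sigma$ back by a diffeomorphism which is holomorphic and equal to $z+O(1/z)$ near infinity may change $\alpha$, but does not change $s$.
\end{oss}

\section{The equation in the spectral parameter}\label{dbarsec}

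\subsection{Solutions of exponential type}

Let $t\in L^2\cap L^\infty(\C)$. A \emph{normalized solution} for $t$ is a continuous function $\psi$ without zeros such that
\[
\partial_{\bar k}\psi=t\bar\psi,\qquad\psi(0)=1,\qquad|\psi(k)|\leq Ce^{C|k|}\text{ for some }C.
\]
We take the branch of $\log\psi$ that vanishes at $0$.

\begin{lem}\label{explem}
\begin{enumerate}[i)]
\item Each normalized solution has an \emph{exponent} $\zeta\in\C$ such that $\log\psi=k\zeta+O(\sqrt{\log|k|})$ at infinity.
\item There is at most one normalized solution with a given exponent.
\item Let $t_j\to t$ a.e., with $t_j$ bounded in $L^2\cap L^\infty$. Let $\psi_j$ be normalized solutions for $t_j$ with exponents $\zeta_j\to\zeta$. Then $\psi_j$ converges locally uniformly to a normalized solution for $t$ with exponent $\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g\in L^2\cap L^\infty$ put
\[
\cC_*g(k)=\frac1\pi\int\frac{k\,g(\kappa)}{\kappa(k-\kappa)},
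\]
so that $\bar\partial\cC_*g=g$ and $\cC_*g(0)=0$. Use the $L^\infty$ bound within distance $1$ of the poles, and the Cauchy--Schwarz inequality elsewhere. This gives
\begin{equation}\label{cauchy}
|\cC_*g(k)|\leq C(\|g\|_2+\|g\|_\infty)\sqrt{\log(2+|k|)}.
\end{equation}
Moreover, $\cC_*$ maps bounded sets to locally equicontinuous sets.

The function $\log\psi-\cC_*(t\bar\psi/\psi)$ is entire and vanishes at $0$. Its real part is at most $C(1+|k|)$, so it equals $k\zeta$ for some $\zeta$. This proves i).

Let $\varepsilon$ be the difference of the logarithms of two solutions with the same exponent. Then $\bar\partial\varepsilon=g\varepsilon$ with $|g|\leq2|t|$. The entire function $\varepsilon e^{-\cC_*g}$ is $o(|k|)$ by \eqref{cauchy}, and it vanishes at $0$. Hence $\varepsilon=0$, which is ii).

For iii), apply the Arzel\`a--Ascoli theorem to $\log\psi_j=k\zeta_j+\cC_*(t_j\bar\psi_j/\psi_j)$. Every limit is the logarithm of a normalized solution for $t$ with exponent $\zeta$. By ii) the whole sequence converges.
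\end{proof}

Suppose that for every $\zeta\in\C$ there are normalized solutions $\Psi_\pm(\zeta,\cdot)$ for $\pm t$ with exponent $\zeta$. We then call
\[
G^c(\zeta,k)=\Re\big(c\Psi_+(\zeta,k)\big)+i\Im\big(c\Psi_-(\zeta,k)\big)
\]
the \emph{model maps} of $t$. They depend only on $t$.

\subsection{The smooth case}

The two lemmas below are versions of standard facts of the $\bar\partial$-method. We prove them in the normalization we need.

Let $\cC$ be convolution with $1/(\pi x)$ on $\C$, and let $\hat\C$ be the Riemann sphere. Let $a\in L^1\cap L^4(\C)$, and let $m\in C(\hat\C)$ solve $\bar\partial m=a\bar m$. By Liouville's theorem,
\begin{equation}\label{similarity}
m=m(\infty)e^{\cC g},\qquad |g|\leq|a|.
\end{equation}
So a solution that vanishes at one point of $\hat\C$ vanishes identically. The operator $m\mapsto\cC(a\bar m)$ is compact on $C(\hat\C)$. Hence the solutions form a real space of dimension two, and the value at any one point of $\hat\C$ can be prescribed.

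For a Schwartz function $q$ and $y\in\C$, let $n_\pm$ solve
\begin{equation}\label{DS}
\partial_{\bar x}n_\pm=\pm q(x)e^{\bar x\bar y-xy}\,\overline{n_\pm},\qquad n_\pm=1+\frac{p_\pm(y)}x+o(1/x).
\end{equation}
Put $\cS q=(p_+-p_-)/2$. Up to a rotation, a conjugation and a unimodular constant, this is the scattering transform of the defocusing Davey--Stewartson II equation. We use the following theorem of Beals and Coifman \cite{BC} and Sung \cite{Sung}; see also \cite{NRT}:
\begin{equation}\label{plancherel}
\cS q\text{ is a Schwartz function, and }\|\cS q\|_2=\|q\|_2.
\end{equation}

\begin{lem}\label{inverselem}
Let $t$ be bounded and satisfy \eqref{sym}, with $|k|^Nt\in L^2$ for all $N\geq0$. Then the model maps of $t$ exist. They are smooth $\gamma$-maps in $\zeta$, for one smooth positive function $\gamma$ on $\C$. If $t\in C_c^\infty(\C)$, then $\|\nabla\log\gamma\|_2=4\|t\|_2$.
\end{lem}

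\begin{proof}
Let $m_\pm(\zeta,\cdot)\in C(\hat\C)$ solve
\[
\partial_{\bar k}m_\pm=\pm te^{\bar k\bar\zeta-k\zeta}\,\overline{m_\pm},\qquad m_\pm(\zeta,0)=1.
\]
Then $\Psi_\pm=e^{k\zeta}m_\pm$. Put $\mu_\pm=m_\pm(\zeta,\infty)$. Since $|k|^Nt\in L^1\cap L^4$ for all $N$, the functions $m_\pm$ are smooth in $\zeta$ with values in $C(\hat\C)$. The identity $k\,\cC g=\pi^{-1}\int g+\cC(kg)$ shows that $k(m_\pm-\mu_\pm)\in C(\hat\C)$. Note that $m_+$ and $im_-$ are a real basis of solutions of the equation with the plus sign.

We first show that $\mu_\pm$ are real. Let $\psi_1,\psi_2\in\{\Psi_+,i\Psi_-\}$ and put $f(k)=\psi_1(k)\psi_2(-k)$. Then $f\in C(\hat\C)$, and \eqref{sym} gives
\[
\frac{\partial_{\bar k}f}{k}=2\Re\Big(\frac{t(k)}k\,\overline{\psi_1(k)}\,\psi_2(-k)\Big).
\]
By the Cauchy--Pompeiu formula, $\Im f(\infty)=\Im f(0)$. Thus $\mu_\pm^2$ are real and $\Re(\mu_+\mu_-)=1$. So $\mu_+\mu_-=1$, and $\mu_\pm$ are both real or both imaginary.

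The function $\Re(\overline{m_+}m_-)$ has no zero on $\hat\C$, because $m_+$ and $im_-$ are independent over $\mathbb{R}$ at every point. It equals $1$ at $k=0$, so it is positive at infinity. This excludes the imaginary case. We define $\gamma=\mu_-/\mu_+=\mu_-^2$.

Write $\zeta=\xi+i\eta$. The functions
\[
i\partial_\xi\Psi_--\gamma\,\partial_\eta\Psi_+\qquad\text{and}\qquad i\partial_\eta\Psi_-+\gamma\,\partial_\xi\Psi_+
\]
solve $\partial_{\bar k}\psi=t\bar\psi$ and vanish at $k=0$. After multiplication by $e^{-k\zeta}$ they belong to $C(\hat\C)$, since $k(m_--\gamma m_+)$ does. Hence both are zero. This is \eqref{sigmamap} for $G^c$.

Finally let $t\in C_c^\infty$. The functions $n_\pm=m_\pm/\mu_\pm$ are those of \eqref{DS} with $q=t$, $x=k$ and $y=\zeta$. Put $\beta=2\cS t(\zeta)$. The function
\[
e^{-k\zeta}\big(i\partial_\xi(e^{k\zeta}n_-)-\partial_\eta(e^{k\zeta}n_+)\big)
\]
solves the equation with the plus sign, and its value at infinity is $-i\beta$. So it equals $(\Im\beta)n_+-i(\Re\beta)n_-$. At $k=0$ this reads
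\[
i\partial_\xi\mu_+-\partial_\eta\mu_-=(\Im\beta)\mu_--i(\Re\beta)\mu_+.
\]
Hence $\partial_\zeta\log\gamma=\beta$ and $|\nabla\log\gamma|=4|\cS t|$. We conclude by \eqref{plancherel}.
\end{proof}

\begin{lem}\label{directlem}
Let $\log\gamma\in C_c^\infty(\C)$, and let $F^c$ and $s$ be as in Remark~\textnormal{\ref{scalerem}}. Then $s$ decreases faster than any power of $|k|$, and $\|\nabla\log\gamma\|_2=4\|s\|_2$. The $F^c$ are the model maps of $\bar s$, and
\begin{equation}\label{gradient}
2\gamma^{1/2}\partial_z\Re F^c=kc\,e^{kz}e^{\cC g},\qquad|g|\leq|\nabla\log\gamma|.
\end{equation}
\end{lem}

\begin{proof}
Put $q=-\frac12\partial_z\log\gamma$. As in \cite{BU}, the function $n=2e^{-kz}\gamma^{1/2}\partial_z\Re F^c$ solves $\partial_{\bar z}n=qe^{\bar k\bar z-kz}\bar n$. At infinity,
\[
n=kc+\frac{k(\alpha c+s\bar c)}z+O(z^{-2}).
\]
So \eqref{gradient} follows from \eqref{similarity}.

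We also have $n=\Re(kc)n_++i\Im(kc)n_-$, with $n_\pm$ as in \eqref{DS} for $x=z$ and $y=k$. Comparing the coefficients of $\bar c/z$ gives $ks=\bar k\,\cS q$. The assertions on $s$ follow from \eqref{plancherel}.

By \eqref{gradient}, $|\nabla F^c|\leq C|kc||e^{kz}|$, with $C$ independent of $k$. Integrating along a ray in the direction $-\bar k$ gives $|F^c|\leq C|c||e^{kz}|$. The real-linear map $c\mapsto F^c(z,k)$ is injective, so $\psi_\pm\neq0$ by \eqref{Fpsi}. Thus $\psi_\pm(z,\cdot)$ are normalized solutions. The bound $|\psi_\pm|\leq C|e^{kz}|$ forces their exponent to be $z$.
\end{proof}

\subsection{Limits of conductivities}

\begin{lem}\label{complem}
Let $\gamma_j$ be smooth and positive, with $\log\gamma_j\rightharpoonup\log\gamma$ in $H^1_\loc(\C)$. Let $G_j=u_j+iv_j$ be locally uniformly bounded $\gamma_j$-maps. Then a subsequence converges in $L^1_\loc$ to a $\gamma$-map $u+iv$, and $\gamma_j^{1/2}\nabla u_j\rightharpoonup\gamma^{1/2}\nabla u$ in $L^2_\loc$.
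\end{lem}

\begin{proof}
By the theorems of Rellich and Trudinger, $\gamma_j^{\pm1/2}\to\gamma^{\pm1/2}$ in $L^p_\loc$ for all $p<\infty$. On any disc $B$, Caccioppoli's inequalities for $u_j$ and $v_j$ give
\begin{equation}\label{cacc}
\int_B\gamma_j|\nabla u_j|^2=\int_B\gamma_j^{-1}|\nabla v_j|^2\leq C\min\Big\{\int_{2B}\gamma_j,\int_{2B}\gamma_j^{-1}\Big\}.
\end{equation}
So $G_j$ is bounded in $W^{1,3/2}_\loc$. Along a subsequence, $G_j\to u+iv$ in $L^1_\loc$ and $\gamma_j^{1/2}\nabla u_j\rightharpoonup Z$ in $L^2_\loc$. In the limit, $\nabla u=\gamma^{-1/2}Z$ and $\nabla v=\gamma^{1/2}Z^\perp$.
\end{proof}

\section{The exact data: proofs of Theorems~\ref{smooththm} and \ref{energythm}}\label{proofsec}

Let $\Lambda$ be totally positive. By \eqref{jensen},
\begin{equation}\label{Elimit}
\lim_{\rho\to\infty}\frac{L(\rho)}{\log\rho}=\frac2\pi\|s\|_2^2\in[0,+\infty].
\end{equation}
Thus \eqref{szego} means that $s\in L^2$.

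\subsection{Bodies of finite energy}

\begin{proof}[Proof of Theorem~\textnormal{\ref{energythm}}]
In Steps 1--3 we assume that $\Lambda$ is totally positive and that $s\in L^2$, and we construct a body.

\emph{Step 1: the conductivity.} Let $\chi\in C_c^\infty(\C)$ be radial, with $0\leq\chi\leq1$ and $\chi=1$ near $0$. The functions $t_j(k)=\chi(2^{-j}k)t(k)$ satisfy \eqref{sym}. Lemma~\ref{inverselem} gives conductivities $\gamma_j$ with $\|\nabla\log\gamma_j\|_2\leq4\|s\|_2$, and model maps $G^c_j$. By Lemma~\ref{explem} iii), the model maps $G^c$ of $t$ exist, and $G_j^c\to G^c$ locally uniformly in $(\zeta,k)$.

We claim that the means $\ell_j$ of $\log\gamma_j$ over $\D$ are bounded. By Trudinger's inequality, $(e^{-\ell_j}\gamma_j)^{\pm1}$ are bounded in $L^1_\loc$. So the energies \eqref{cacc} of $G_j^c(\cdot,k)$ are $O(e^{-|\ell_j|})$.

If $\ell_j\to+\infty$ along a subsequence, the Cauchy--Schwarz inequality gives $\nabla\Re G_j^c\to0$ in $L^1_\loc$ for all $c$ and $k$. Then $\Psi_+(\zeta,\cdot)$ does not depend on $\zeta$. This is impossible, since its exponent is $\zeta$. If $\ell_j\to-\infty$, the same argument applies to $\Im G^c_j$ and $\Psi_-$. The claim is proved.

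Along a subsequence, $\log\gamma_j\rightharpoonup\log\gamma$ in $H^1_\loc$, and
\begin{equation}\label{upper}
\|\nabla\log\gamma\|_2\leq4\|s\|_2.
\end{equation}
By Lemma~\ref{complem}, every $G^c(\cdot,k)$ is a $\gamma$-map.

\emph{Step 2: the coordinates.} Fix $z\in\De$. By Lemma~\ref{idlem}, the functions $\psi_\pm(z,\cdot)=A\pm\bar B$ have no zeros. By Proposition~\ref{posprop}, they are bounded by $2e^{2|z||k|}$. So they are normalized solutions for $\pm t$.

Write $F^1=A+B=e^{k\varphi(z,k)}$ with $\varphi(\cdot,k)\in\Sigma$. Then $k\varphi(z,k)$ is continuous in $k$ and tends to $0$ with $k$. Since $|B/A|\leq1/|z|$, we have
\[
\log\psi_\pm(z,k)-k\varphi(z,k)=\log(1\pm\bar B/A)-\log(1+B/A)=O(1)
\]
as $k\to\infty$. So $\psi_+$ and $\psi_-$ have the same exponent $\Phi(z)$, and
\begin{equation}\label{Phi}
\Phi(z)=\lim_{k\to\infty}\varphi(z,k).
\end{equation}
By compactness, $\Phi\in\Sigma$. Lemma~\ref{explem} ii) now gives
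\begin{equation}\label{match}
F^c(z,k)=G^c(\Phi(z),k),\qquad z\in\De.
\end{equation}

In particular, the $\gamma$-map $G^1(\cdot,1)$ is holomorphic and nonconstant on $\Phi(\De)$. Hence $\gamma=1$ a.e.\ there, and $(\gamma,\Phi)$ is a body of finite energy.

\emph{Step 3: its data.} The function $\log\gamma$ is the sum of a bounded function and a function with arbitrarily small norm in $H^1$, hence in $BMO$. By the John--Nirenberg inequality, $\gamma$ is a Muckenhoupt $A_2$ weight. Mollifiers therefore converge in $L^2(\gamma)$. So the real part of one $\gamma$-map, multiplied by a cutoff, is an admissible test function in the equation for another. Green's formula gives $\Im\oint\tilde G\,dG=0$ on large circles, for any two $\gamma$-maps $G$ and $\tilde G$ on $\C$.

Let $G$ be a $\gamma$-map on $\C$. Write $G\circ\Phi=g+h$ in $\De$, with $g$ entire and $h=O(1/z)$. By \eqref{match} and Lemma~\ref{alglem} iii),
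\[
\Im\oint_{|z|=2}(p+Rp)\,d(g+h)=0
\]
for every polynomial $p$. Subtract \eqref{recip} for the pair $p+Rp$ and $g+Rg$. Since $Rp$ and $h-Rg$ both vanish at infinity, what remains is $\Im\oint p\,d(h-Rg)=0$. As $p$ is arbitrary, $h=Rg$. So $G\circ\Phi\in\cE$, and the body has data $\Lambda$.

\emph{Step 4: necessity.} Now let $(\gamma,\Phi)$ be any body of finite energy with data $\Lambda\in\cD$. Define $\gamma_j$ by mollifying $\log\gamma$. We may assume that $\gamma_j=1$ for $|\zeta|\geq5/2$ and on $\Phi(\{|z|\geq\rho_j\})$, where $\rho_j>1$ and $\rho_j\to1$. Extend $\Phi$ from $\{|z|\geq\rho_j\}$ to a diffeomorphism of $\C$, and let $\sigma_j$ be the pull-back of $\gamma_j$. This is a smooth tensor, equal to $I$ for $|z|\geq\rho_j$.

For a polynomial $p$ we have $p+R_{\sigma_j}p=G_j\circ\Phi$ on $\{|z|>\rho_j\}$, where $G_j$ is a $\gamma_j$-map on $\C$. By \eqref{entries} and the maximum principle, the $G_j$ are locally uniformly bounded. Every limit $G$ given by Lemma~\ref{complem} is a $\gamma$-map with $G\circ\Phi=p+O(1/z)$. By hypothesis, $G\circ\Phi=p+Rp$. So the entries of $R_{\sigma_j}$ converge to those of $R$.

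By Lemma~\ref{dilationlem}, $\Lambda$ is a limit in $\cD$ of Dirichlet-to-Neumann maps of smooth tensors. Hence it is totally positive, and $\tau>0$.

Let $s_j$ be the coefficient of $\gamma_j$. By Remark~\ref{scalerem} it is also that of $\sigma_j$, and $|s_j|\leq3$. The solutions \eqref{Fdef} depend continuously on $\Lambda$ and $k$. So $r_js_j(r_jk)\to s(k)$ locally uniformly along the subsequence of Lemma~\ref{dilationlem}, and therefore $s_j\to s$. Lemma~\ref{directlem} and Fatou's lemma give
\begin{equation}\label{lower}
4\|s\|_2\leq\|\nabla\log\gamma\|_2.
\end{equation}
This proves \eqref{szego}.

\emph{Step 5: uniqueness and the sum rule.} We keep the notation of Step 4. The $s_j$ are bounded in $L^2\cap L^\infty$. By Lemmas~\ref{directlem} and \ref{explem} iii), the exponential solutions of $\gamma_j$ converge locally uniformly to the model maps $G^c$ of $\bar s$. So the $G^c$ are $\gamma$-maps, and $e^{-k\zeta}G^c\to c$ as $\zeta\to\infty$.

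By hypothesis $G^c\circ\Phi\in\cE$, so $G^c\circ\Phi=F^c$. Thus $\Phi(z)$ is the exponent of $\psi_+(z,\cdot)$, which depends only on $\Lambda$.

Apply \eqref{gradient} to $\gamma_j$ with $c=k=1$. The functions $g_j$ are bounded in $L^2$ and supported in a fixed disc, so $\cC g_j$ is bounded in $H^1_\loc$. Along a subsequence, $e^{\cC g_j}$ converges in $L^2_\loc$ to the exponential of an $H^1_\loc$ function. By Lemma~\ref{complem}, $\nabla\Re G^1(\cdot,1)\neq0$ a.e. Hence
\[
\gamma=\frac{|\nabla\Im G^1(\cdot,1)|}{|\nabla\Re G^1(\cdot,1)|}
\]
also depends only on $\Lambda$.

The body is therefore the one constructed in Steps 1--3. Both \eqref{upper} and \eqref{lower} apply to it, and with \eqref{Elimit} they give \eqref{sumrule}.
\end{proof}

\begin{oss}\label{multirem}
The conductivities $\gamma_j$ of Step 1 are truncated $\bar\partial$-reconstructions, as in \cite{KLMS}. By uniqueness, the whole sequence $\nabla\log\gamma_j$ converges weakly to $\nabla\log\gamma$. By the sum rule the norms converge, so the convergence is strong in $L^2$. Setting $\gamma_{-1}=1$ and $t_{-1}=0$, we get
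\[
\nabla\log\gamma=\sum_{j\geq0}\nabla\log\frac{\gamma_j}{\gamma_{j-1}},\qquad
\|\nabla\log\gamma\|_2^2=16\sum_{j\geq0}\int\big(|t_j|^2-|t_{j-1}|^2\big).
\]
This is a multiscale expansion with an energy identity, in the spirit of \cite{TNV,MNR}, whose convergence follows from conditions on the data alone.
\end{oss}

\subsection{Smooth conductivities}

\begin{proof}[Proof of Theorem~\textnormal{\ref{smooththm}}]
Let $\Lambda$ be totally positive, with $E=\frac2\pi\|s\|_2^2<\infty$. By \eqref{jensen},
\[
L(\rho)-E\log\rho=-\frac2\pi\int|s|^2\log\min\{|k|,\rho\}.
\]
The decrease of this function from $\rho$ to $2\rho$ lies between
\[
\frac{2\log2}\pi\int_{|k|>2\rho}|s|^2\qquad\text{and}\qquad\frac{2\log2}\pi\int_{|k|>\rho}|s|^2.
\]
Together with \eqref{Elimit}, this shows that, given 1), condition 2) is equivalent to
\begin{equation}\label{moments}
|k|^Ns\in L^2(\C)\quad\text{for every }N\geq0.
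\end{equation}

\emph{Necessity.} Let $\sigma$ be as in the statement. If $u_f$ is the potential with boundary values $f$, and $h$ is harmonic in $\D$, then
\[
\langle(\Lambda_\sigma-\Lambda_0)f,h\rangle=\int_\D(\sigma-I)\nabla u_f\cdot\nabla h.
\]
Since $\sigma-I$ vanishes to infinite order on $\T$, this is $O(n^{-N})\|f\|_{H^{1/2}}$ for $h=\Re(cz^n)$, $|c|=1$, and every $N$. By symmetry the kernel of $\Lambda_\sigma-\Lambda_0$ is smooth. So $\Lambda_\sigma\in\cD$, and it is totally positive by Subsection~\ref{necsub}.

Isothermal coordinates \cite{AIM} give a diffeomorphism of $\C$ which restricts to some $\Phi\in\Sigma$ and carries $\sigma$ to a scalar $\gamma$ with $\log\gamma\in C_c^\infty$. The body $(\gamma,\Phi)$ has data $\Lambda_\sigma$. Remark~\ref{scalerem} and Lemma~\ref{directlem} give \eqref{moments}.

\emph{Sufficiency.} Assume 1) and \eqref{moments}. Lemma~\ref{inverselem} applies to $t=\bar s$ itself, so the model maps $G^c$ are smooth $\gamma$-maps for a smooth $\gamma$. Step 2 of the previous proof gives $\Phi\in\Sigma$ such that \eqref{match} holds and $\gamma=1$ on $\Phi(\De)$. We must control $\Phi$ up to $\T$.

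By \eqref{match}, $G^1(\cdot,1)$ is the exponential solution of $\gamma$ with $c=k=1$. By Remark~\ref{scalerem} it equals $e^{\varphi_\gamma}$, where $\varphi_\gamma$ is a homeomorphism of $\C$. Its Jacobian $\gamma|\nabla\Re G^1|^2$ is positive by \eqref{gradient}. So $\varphi_\gamma$ is a diffeomorphism, and $\Phi=\varphi_\gamma^{-1}\circ\varphi(\cdot,1)$.

The function $\varphi(\cdot,1)$ is bounded near $\T$, and its exponential $F^1(\cdot,1)$ is smooth up to $\T$. Hence $\varphi(\cdot,1)$ and $\Phi$ are smooth up to $\T$.

The functions $\Re G^c\circ\Phi=\Re F^c$ span a dense subspace of $C^\infty(\T)$. So $\Phi$ is injective on $\T$, and its tangential derivative has no zeros. Thus $\Phi$ is a smooth embedding of $\overline{\De}$. By the smooth Schoenflies theorem it extends to a diffeomorphism $\Theta$ of $\C$. Put
\[
\sigma=(\gamma\circ\Theta)\,(\det D\Theta)\,(D\Theta)^{-1}(D\Theta)^{-T}.
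\]
This tensor is smooth and equals $I$ on $\De$. The functions $G^c\circ\Theta$ are $\sigma$-maps which agree with $F^c$ on $\T$. Hence
\[
\Lambda_\sigma\Re F^c=\partial_\theta\Im F^c=\Lambda\Re F^c,
\]
and $\Lambda_\sigma=\Lambda$ by density.

\emph{The scalar case.} By \eqref{Phi}, the additional condition says that $\Re\Phi(z)=\Re z$ for $|z|=2$. This is equivalent to $\Phi=\mathrm{id}$. If it holds, we take $\Theta=\mathrm{id}$ and $\sigma=\gamma$. Conversely, if $\sigma$ is scalar, then $(\sigma,\mathrm{id})$ is a body with data $\Lambda$, and $\Phi=\mathrm{id}$ by the uniqueness in Theorem~\ref{energythm}.
\end{proof}

\appendix

\section{Optimality of the conditions}\label{optsec}

\begin{exam}\label{holeex}
Total positivity alone is not sufficient, even if all bounded measurable tensors are allowed. Let $\Lambda\in\cD$ be the Dirichlet-to-Neumann map of the homogeneous disc with a concentric insulating hole of radius $a<1$. Then $R(cz^m)=\bar ca^{2m}z^{-m}$ for $m\geq1$. The operator $\Lambda$ is the limit of the data of inclusions whose conductivity tends to zero, so it is totally positive.

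The space $\cE$ consists of the functions holomorphic in $\{|z|\geq a\}$ with constant imaginary part on $\{|z|=a\}$. Hence $F^1=\exp(kz+\bar ka^2/z)$, and
\[
\varphi(z,k)=z+\frac{\bar k}k\,\frac{a^2}z
\]
has no limit as $k\to\infty$. For the data of any conductivity tensor this limit exists, by \cite[Theorem~7.2]{AP} and \cite{APL}. So $\Lambda$ is not of the form $\Lambda_\sigma$.

The determinant can be computed. The imaginary part of $F^i/F^1$ on $\{|z|=a\}$ is a constant multiple of $1/F^1$. Expanding it in a Fourier series gives
\[
s=a\,\frac{\bar k}{|k|}\,\frac{I_1(2a|k|)}{I_0(2a|k|)},\qquad\alpha=a^2\bar k-s,
\]
where $I_0$ and $I_1$ are the modified Bessel functions. By Lemma~\ref{alglem} ii),
\[
\tau(k)=e^{-a^2|k|^2}I_0(2a|k|).
\]
Thus $L(\rho)\sim a^2\rho^2$, and \eqref{szego} fails.
\end{exam}

\begin{exam}
The condition on $L$ alone is not sufficient either. Fix $0<\varepsilon<1$, and define $\Lambda\in\cD$ by $R(cz)=\varepsilon c/z$ and $R(cz^m)=0$ for $m\neq1$. By \eqref{Gamma},
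\[
\tau(k)=|1-\varepsilon k^2/2|^2.
\]
For large $\rho$ we have $L(\rho)=-4\log\rho-2\log(\varepsilon/2)$. So both \eqref{szego} and condition 2) of Theorem~\ref{smooththm} hold. However, $\tau$ has zeros. By Proposition~\ref{posprop} and Theorem~\ref{closurethm}, $\Lambda^{-1}$ lies at a positive distance from the data of all conductivity tensors.
\end{exam}

\end{document}
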